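\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
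\newcommand{\vv}{\mathfrak{v}}
\newcommand{\one}{\mathbf{1}}

\title{Fourier uniqueness on quadrics and Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs of positive definite quadratic forms on $\R^d$ for which a Schwartz function is determined by its values on the positive integer level sets of the first form and the values of its Fourier transform on those of the second. Outside a critical case, which we also settle, only the densest axis matters. For indefinite forms the threshold is no longer a density: for two families of hyperbolas in the plane, it is the boundary of the Riley slice. These results rest on a criterion that links Fourier uniqueness to the discreteness of a group of M\"obius transformations. As an application, we show that coordinatewise square roots of lattices in $\R^d$, $d\ge2$, never form a uniqueness pair, completing a result of Radchenko and Stoller, and we prove a sharp uniqueness theorem for square roots of Gaussian integers.
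\end{abstract}
\maketitle

\section{Introduction}

Suppose that a Schwartz function $f\in\Ss(\R^d)$ vanishes on a set $Z$ and that its Fourier transform
\[
\mathcal Ff(\xi)=\hat f(\xi)=\int_{\R^d}f(x)e^{-2\pi i\langle x,\xi\rangle}\,dx
\]
vanishes on a set $Z'$. If this forces $f=0$, then $(Z,Z')$ is called a \emph{uniqueness pair}. Which feature of two given sets decides whether they form such a pair?

Radchenko and Viazovska \cite{RV} discovered that an even Schwartz function on the line is determined by the values of $f$ and $\hat f$ at the points $\sqrt n$, $n\ge0$. Two lines of research have grown out of their theorem.

The first keeps the quadratic structure of the nodes. Stoller \cite{St} proved uniqueness for the spheres $|x|^2=n$, $n\ge1$, when $d\ge5$, and in lower dimensions with additional data at the origin; see also \cite{BHMRV,BRS}. Radchenko and Stoller \cite{RS} extended the result for $d\geq 5$ to denser families of spheres. Ramos and Stoller \cite{RaSt} deformed the spheres, with ellipsoids as one of their main goals. Their method allows the $n$th sphere to move by less than $n^{-10n}$, so it does not reach the level sets of any other quadratic form.

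The second line replaces structure by density. Kulikov, Nazarov and Sodin \cite{KNS} found the sharp threshold for the size of the gaps on the line, and Adve \cite{Adve} obtained density criteria in all dimensions.

These works leave open the basic case of two arbitrary quadratic forms. For a real symmetric matrix $A$, put
\[
Z_A=\{x\in\R^d\setminus\{0\}:\ Ax\cdot x\in\Z\}.
\]
A linear change of variables can simplify $Z_A$, but it acts contragrediently on a frequency set $Z_B$, and the eigenvalues of $AB$ remain as invariants. In this paper we decide whether $(Z_A,Z_B)$ is a uniqueness pair for all positive definite $A$ and $B$. We also decide it for rectangular hyperbolas, for all parameters outside a Jordan curve and for a dense set of parameters on it.

The proofs rely on a general criterion. To state it, write $\R^d=\A=\F_1\times\dots\times\F_r$, where each $\F_j$ is $\R$ or $\C$, and use the pairing $\langle x,\xi\rangle=\sum_j\real(x_j\xi_j)$. It differs from the Euclidean one only by complex conjugation, which affects none of our statements. For $\ell\in\A$ let $Q_\ell(x)=\sum_j\real(\ell_jx_j^2)$. Let $L,M\subset\A$ be discrete additive subgroups, each with nonzero projection to every factor. Define
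\begin{gather*}
Z(L)=\{x\ne0:\ Q_\ell(x)\in\Z\text{ for all }\ell\in L\},\qquad I(L)=\sum_{\ell\in L}(e^{2\pi iQ_\ell}-1)\Ss(\A),\\
V(L,M)=\{f\in\Ss(\A):\ f|_{Z(L)}=0,\ \hat f|_{Z(M)}=0\}.
\end{gather*}
Functions in $I(L)$ vanish on $Z(L)$, and Lemma \ref{lem:division} gives the converse in the cases we need. Let $\Gamma=L*M$ be the free product, and write $t_\ell,u_m\in\Gamma$ for the elements given by $\ell\in L$, $m\in M$. Define $\iota_j:\Gamma\to\SL_2(\F_j)$ by
\[
\iota_j(t_\ell)=\begin{pmatrix}1&2\ell_j\\0&1\end{pmatrix},\qquad
\iota_j(u_m)=\begin{pmatrix}1&0\\-2m_j&1\end{pmatrix}.
\]
Let $\bar\iota_j$ be the induced map to $\PSL_2(\F_j)$, and let $\bar\iota=(\bar\iota_1,\dots,\bar\iota_r)$.

\begin{theoremA}
With this notation, the following statements hold.
\begin{enumerate}[(i)]
\item If $\bar\iota$ is not injective, or if its image is not discrete, then $V(L,M)$ is infinite dimensional.
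\item Suppose that, for some $j$ with $\F_j=\C$, the map $\bar\iota_j$ is injective and its image is a geometrically finite Kleinian group. If $f\in I(L)$ and $\hat f\in I(M)$, then $f=0$.
\item Suppose that $L=\Z\ell$, $M=\Z m$ and $|\ell_jm_j|>1$ for some $j$ with $\F_j=\R$. Then $V(L,M)=0$.
\end{enumerate}
\end{theoremA}

In (ii) and (iii) a single factor suffices, whatever happens in the others. Our first theorem combines this with an analysis of the critical case.

\begin{theorem}\label{thm:ellipsoids}
Let $d\ge1$, let $A,B$ be positive definite $d\times d$ matrices, and let $\mu_1\ge\dots\ge\mu_d>0$ be the eigenvalues of $AB$. Then $(Z_A,Z_B)$ is a uniqueness pair if and only if
\[
\mu_1>1,\qquad\text{or}\qquad \mu_1=1\quad\text{and}\quad\sum_{j=1}^d\arcsin\sqrt{\mu_j}\ge2\pi .
\]
If $\mu_1<1$, the space of Schwartz functions with $f|_{Z_A}=0$ and $\hat f|_{Z_B}=0$ is infinite dimensional.
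\end{theorem}

For $A=B=\mathrm{Id}$ the condition reads $d\ge4$. Shrinking one axis of the spheres on one side, by any amount, gives uniqueness in every dimension, even if all other axes are stretched enormously. In $\R^4$, stretching one axis by any amount destroys uniqueness. In $\R^d$ with $d\ge5$, one may stretch $d-4$ axes at will.

For indefinite forms, $AB$ can have non-real eigenvalues. The model case is $\R^2=\C$ with the families of hyperbolas
\[
H_\mu=\{x\in\C:\ \real(\mu x^2)\in\Z\},\qquad\mu\in\C\setminus\{0\}.
\]
Let $\Gamma_\mu\le\PSL_2(\C)$ be generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2\mu&1\end{smallmatrix}\right)$. The \emph{Riley slice} $\mathcal R$ is the open set of those $\mu$ for which $\Gamma_\mu$ is free and discrete and the quotient of its domain of discontinuity is a four times punctured sphere \cite{KS}. These groups are geometrically finite. By a theorem of Ohshika and Miyachi \cite{OM}, $\partial\mathcal R$ is a Jordan curve, and $\Gamma_\mu$ is free of rank two and discrete exactly when $\mu\in\overline{\mathcal R}$. The points of $\partial\mathcal R$ at which $\Gamma_\mu$ is geometrically finite are called \emph{cusps}. They are dense in $\partial\mathcal R$ \cite{CCHS}.

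\begin{theorem}\label{thm:riley}
If $\mu\in\mathcal R$, or if $\mu$ is a cusp, then $(H_1,H_\mu)$ is a uniqueness pair. If $\mu\notin\overline{\mathcal R}$, the space of $f\in\Ss(\C)$ with $f|_{H_1}=0$ and $\hat f|_{H_\mu}=0$ is infinite dimensional.

Moreover, in any dimension, $(Z_A,Z_B)$ is a uniqueness pair whenever $AB$ is invertible, is diagonalizable over $\C$, and has an eigenvalue in $\mathcal R$.
\end{theorem}

The slice meets the real axis in $\{|\mu|>1\}$ and the imaginary axis in $\{|\mu|>1/2\}$, and the four endpoints are cusps. So, if $f$ vanishes where $x_1^2-x_2^2\in\Z$ and $b>0$, then the vanishing of $\hat f$ on $\{\xi_1^2-\xi_2^2\in b\Z\}$ forces $f=0$ exactly when $b\le1$. After a rotation of this set by $45^\circ$, the condition becomes $b\le2$.

\begin{remark}
Theorem \ref{thm:riley} leaves undecided the points of $\partial\mathcal R$ at which $\Gamma_\mu$ is geometrically infinite. There the limit set is the whole sphere, and our argument does not apply. We also make no claim about convergent interpolation formulas.
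\end{remark}

We now describe the proofs and their sources. The group $\bar\iota(\Gamma)$ appears, for real factors, in \cite{RS}, where relations in it are used to construct non-uniqueness examples. Gerbelli-Gauthier and Venkatesh \cite{GV} interpreted the theorem of \cite{RV} as a vanishing result for group cohomology with coefficients in the Weil representation, and this viewpoint underlies our arguments. The main difficulty in part (i) is that a non-discrete group need not have any relations. We replace relations by averages along infinite words whose partial products stay bounded. These averages are detected by finite dimensional representations, and an analytic deformation carries them to the Weil representation.

For parts (ii) and (iii) we attach to $f$ a harmonic or holomorphic function and continue it across the domain of discontinuity. The Poincar\'e series we use are related to those in \cite{Knopp,St}; see also \cite{BO} for cohomology of Fuchsian groups of infinite covolume. In the critical case of Theorem \ref{thm:ellipsoids} we use Schwarz triangle maps as modular embeddings, as in \cite{CW}, together with twisted modular forms in the sense of \cite{MZ}. The number $2\arcsin\sqrt{\mu_j}$ is the area of a hyperbolic triangle.

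We end with an application to discrete sets. For a lattice $\Lambda\subset\R^d$ let $\sqrt\Lambda=\{x:(x_1^2,\dots,x_d^2)\in\Lambda\}$. Radchenko and Stoller \cite{RS} asked whether there are interpolation formulas with such nodes when $d\ge2$. They ruled them out when the associated group is discrete, and gave reasons to expect that discreteness is necessary. Part (i) of Theorem A removes this restriction. With complex square roots the answer is different.

\begin{theorem}\label{thm:lattices}
\begin{enumerate}[(i)]
\item Let $d\ge2$ and let $\Lambda_1,\Lambda_2\subset\R^d$ be any lattices. The space of $f\in\Ss(\R^d)$ with $f|_{\sqrt{\Lambda_1}}=0$ and $\hat f|_{\sqrt{\Lambda_2}}=0$ is infinite dimensional.
\item Let $\alpha>0$. Consider the space of $f\in\Ss(\C)$ such that $f$ and $\hat f$ vanish on $\{x\in\C:x^2\in\alpha\Z[i]\}$, and their derivatives of order at most two vanish at the origin. This space is zero if $\alpha\le1$ and infinite dimensional if $\alpha>1$.
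\end{enumerate}
\end{theorem}

\section{Proof of Theorem A}\label{sec:A}

The three parts are proved independently. Section \ref{sec:ellipsoids} will use Proposition \ref{prop:theta} in addition to the theorem itself.

\subsection{Set up}
Let $T_\ell$ denote multiplication by $e^{2\pi iQ_\ell}$. The formulas
\[
\pi(t_\ell)=T_\ell,\qquad\pi(u_m)=\mathcal F^{-1}T_m\mathcal F
\]
define a representation of $\Gamma$ on $\Ss(\A)$, which is unitary on $L^2$. It is a tensor product of representations $\pi_j$ acting in the variables $x_j$, and it preserves the parity in each $x_j$. We write $\pi=\pi_1\otimes\pi'$ and $x=(x_1,x')$. The space $V(L,M)$ is invariant under each sign change $x_j\mapsto-x_j$. We fix bases $(\ell^a)$ of $L$ and $(m^b)$ of $M$, and put $t_a=t_{\ell^a}$, $u_b=u_{m^b}$.

Let $G_j$ be the universal cover of $\SL_2(\F_j)$ and $G=\prod_jG_j$. Viewing the generating matrices as exponentials of nilpotent ones, we lift $(\iota_j)$ to $\tilde\iota:\Gamma\to G$. This also defines $t_\ell\in G$ for every $\ell\in\A$. We omit $\tilde\iota$ when no confusion can arise. Fix $S\in G$ acting by $\zeta\mapsto-1/\zeta$ in each factor, so that $u_m=S^{-1}t_mS$ in $G$.

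Suppose that $\F_j=\R$. For $\epsilon\in\{0,1\}$, $k=\frac12+\epsilon$ and $\tau$ in the upper half-plane $\H$, put $g_\tau(x)=x^\epsilon e^{\pi i\tau x^2}$. Then
\begin{equation}\label{eq:gauss-real}
\hat g_\tau=(-i)^\epsilon(\tau/i)^{-k}g_{-1/\tau},\qquad\pi_j(\gamma)g_\tau=\gamma'(\tau)^{k/2}g_{\gamma\tau}.
\end{equation}
The second formula follows from the first on generators; the power of $\gamma'$ is defined by continuity on $G_j$. With $w=(\tau-i)/(\tau+i)$, the generating function of the Laguerre polynomials gives
\begin{equation}\label{eq:laguerre}
(1-w)^{-k}g_\tau=\sum_{n\ge0}h_nw^n,\qquad\|h_n\|_2^2\asymp(1+n)^{k-1},
\end{equation}
where the $h_n$ are the Hermite functions of parity $\epsilon$.

If $\F_j=\C$, put $g_\zeta(x)=e^{\pi i\real(\zeta x^2)}$ for $\zeta\in\C$. In the sense of distributions,
\begin{equation}\label{eq:gauss-complex}
\hat g_\zeta=|\zeta|^{-1}g_{-1/\zeta}\quad(\zeta\neq0),\qquad\pi_j(\gamma)g_\zeta=|\gamma'(\zeta)|^{1/2}g_{\gamma\zeta}\quad(\gamma\zeta\ne\infty).
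\end{equation}

\subsection{Proof of part (i) in Theorem A}

\subsubsection{A family of representations}
Let $X_j=\F_j\cup\{\infty\}$, with coordinate $\zeta_j$. We identify $X_j$ with the unit circle via $w_j=(\zeta_j-i)/(\zeta_j+i)$ if $\F_j=\R$, and with the round sphere if $\F_j=\C$. Let $X=\prod_jX_j$, with rotation invariant probability measure $dp$. Let $\mathcal T$ be the space of smooth functions on $X$ that extend holomorphically to the unit disc in each circle variable. Let $\mathcal N$ be the space of $\varphi\in C^\infty(X)$ with $\int\varphi v\,dp=0$ for all $v\in\mathcal T$. For $g\in G$ and $p\in X$ put
\[
\begin{aligned}
c_j(g,p)&=\tfrac14\log g_j'(w_j),&\kappa_j&=(1-i\zeta_j)^{1/2}&&\text{if }\F_j=\R,\\
c_j(g,p)&=\tfrac12\log|g_j'(p_j)|,&\kappa_j&=(1+|\zeta_j|^2)^{1/2}&&\text{if }\F_j=\C.
\end{aligned}
\]
The derivatives are taken in the disc coordinate and in the round metric, respectively. For $z\in\C^r$, the formula
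\[
(v|_zg)(p)=\exp\Big(\sum_jz_jc_j(g,p)\Big)v(gp)
\]
defines a right action of $G$ that preserves $\mathcal T$. Let $\sigma_z$ be the dual left action on $C^\infty(X)$, defined by $\int(\sigma_z(g)\varphi)v\,dp=\int\varphi\,(v|_zg)\,dp$. It preserves $\mathcal N$ and is entire in $z$. Both actions extend to compactly supported measures on $G$ by integration.

If $\real z_j<2$ for all $j$ and $x\in\A$, the function $e_{z,x}=e^{\pi iQ_\zeta(x)}\prod_j\kappa_j^{z_j}$ is integrable on $X$. We put
\[
P_z\varphi(x)=\int_X\varphi\,e_{z,x}\,dp,\qquad\one=(1,\dots,1).
\]

\begin{lemma}\label{lem:P}
Let $\real z_j<2$ for all $j$, and let $\varphi\in C^\infty(X)$.
\begin{enumerate}[(a)]
\item $P_z\sigma_z(t_\ell)\varphi=T_\ell P_z\varphi$ for all $\ell\in\A$.
\item $P_\one\varphi\in\Ss(\A)$, and its Fourier transform is a nonzero constant times $P_\one\sigma_\one(S)\varphi$.
\item $P_z\mathcal N=0$, and the kernel of $P_\one$ is $\mathcal N$.
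\end{enumerate}
\end{lemma}

\begin{proof}
We have $e^{c_j(t_\ell,p)}=\kappa_j(\zeta_j)/\kappa_j(\zeta_j+2\ell_j)$. Hence $e_{z,x}|_zt_\ell=e^{2\pi iQ_\ell(x)}e_{z,x}$, which gives (a).

The formula in (b) follows from \eqref{eq:gauss-real} and \eqref{eq:gauss-complex}, and so does its analogue for the Fourier transform in a single variable. If all $\zeta_j$ are bounded on the support of $\varphi$, then $P_\one\varphi$ is a Schwartz function of $(x_1^2,\dots,x_r^2)$, and hence of $x$. A partition of unity and partial Fourier transforms reduce the general case to this one.

The function $e_{z,x}$ is a product of functions of one variable, and those of the circle variables lie in the Hardy space $H^1$. So it lies in the $L^1$-closure of $\mathcal T$, and $P_z\mathcal N=0$. Conversely, suppose that $P_\one\varphi=0$, and integrate this against products of even Schwartz functions of the $x_j$. In a real variable, $h_n$ produces a nonzero multiple of $w_j^n$, by \eqref{eq:laguerre}. In a complex variable, every function in $C_c^\infty(\C)$ is produced, by Fourier inversion. Products of these functions span a dense subspace of the $L^1$-closure of $\mathcal T$, so $\varphi\in\mathcal N$.
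\end{proof}

We call a measure $\eta$ on $G$ a \emph{cycle} if
\[
\eta=\sum_a(t_a-1)*\alpha_a=\sum_b(u_b-1)*\beta_b
\]
for some compactly supported complex measures $\alpha_a,\beta_b$. Here group elements stand for point masses. Let $\mathcal T_z$ be the space of $v\in\mathcal T$ such that $v|_z\eta=0$ for all cycles $\eta$.

\begin{lemma}\label{lem:deform}
If $\mathcal T_{z^0}$ has codimension at least $n$ in $\mathcal T$ for some $z^0\in\C^r$, then $\dim V(L,M)\ge n$.
\end{lemma}

\begin{proof}
Put $z(s)=z^0+s(\one-z^0)$. By assumption there are cycles $\eta_i$, functions $\psi_i\in C^\infty(X)$ and $v_i\in\mathcal T$, for $1\le i\le n$, such that the entire functions
\[
\varphi_i(s)=\sigma_{z(s)}(\eta_i)\psi_i,\qquad\delta(s)=\det\Big(\int\varphi_i(s)v_{i'}\,dp\Big)_{i,i'}
\]
satisfy $\delta(0)\ne0$. By Lemma \ref{lem:P}(a) and $Su_m=t_mS$, we have, for $s$ near $1$,
\begin{equation}\label{eq:vanish}
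P_{z(s)}\varphi_i(s)=0\text{ on }Z(L),\qquad P_{z(s)}\sigma_{z(s)}(S)\varphi_i(s)=0\text{ on }Z(M).
\end{equation}
Suppose that $\sum_i\lambda_i\varphi_i(1)\in\mathcal N$ with, say, $\lambda_1=1$. Replace $\varphi_1(s)$ by
\[
(s-1)^{-1}\sum_i\lambda_i\big(\varphi_i(s)-\varphi_i(1)\big).
\]
This function is entire, and \eqref{eq:vanish} remains true by Lemma \ref{lem:P}(c). The determinant $\delta$ is divided by $s-1$ and remains entire. So after finitely many steps the $\varphi_i(1)$ are linearly independent modulo $\mathcal N$. By Lemma \ref{lem:P} and \eqref{eq:vanish}, the functions $P_\one\varphi_i(1)$ are then linearly independent elements of $V(L,M)$.
\end{proof}

To construct cycles we use the Fox derivative $D:\Gamma\to\Z\Gamma$ determined by
\[
D(t_\ell)=t_\ell-1,\qquad D(u_m)=0,\qquad D(\gamma_1\gamma_2)=D(\gamma_1)\gamma_2+D(\gamma_2).
\]
Induction on the length of $\gamma$ shows that
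\begin{equation}\label{eq:fox}
D(\gamma)\in\sum_a(t_a-1)\Z\Gamma,\qquad\gamma-1-D(\gamma)\in\sum_b(u_b-1)\Z\Gamma .
\end{equation}

\subsubsection{Groups with a relation}
Suppose that $\bar\iota$ is not injective. Choose $\gamma\ne1$ in its kernel with the fewest syllables. Since $\bar\iota$ is injective on $L$ and on $M$, we may assume after conjugation that $\gamma$ begins with a syllable in $L$ and ends with one in $M$. Then $D(\gamma)$ is the alternating sum of the nonempty final segments of $\gamma$. By minimality these have distinct images under $\bar\iota$, so $\bar\iota(D(\gamma))\ne0$.

Put $\gamma_0=t_1^{-1}\gamma t_1\gamma^{-1}$. As $\tilde\iota(\gamma)$ is central, $\tilde\iota(\gamma_0)=1$. Hence $\eta=\tilde\iota(D(\gamma_0))$ is a cycle, by \eqref{eq:fox}. Its image in the group ring of $\bar\iota(\Gamma)$ is
\[
\bar\iota(D(\gamma))\big(\bar\iota(t_1)-1\big),
\]
which is nonzero because $\bar\iota(t_1)$ has infinite order. So $v|_0\eta=\sum_gn_g\,v\circ g$ is a nontrivial finite combination of compositions with distinct maps $g$. This operator has infinite rank on $\mathcal T$. Indeed, we can choose arbitrarily many points $p_i$ in the product of the open discs and spheres such that all the points $gp_i$ are distinct, and prescribe $v$ freely there. Lemma \ref{lem:deform} gives $\dim V(L,M)=\infty$.

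\subsubsection{Non-discrete groups}
Now suppose that $\bar\iota$ is injective with non-discrete image. Let $H$ be the closure of $\tilde\iota(\Gamma)$ in $G$, with Lie algebra $\mathfrak h$.

We have $\mathfrak h\ne0$. To see this, take $\gamma_n\ne1$ with $\bar\iota(\gamma_n)\to1$. The commutators of $\gamma_n$ with the generators tend to $1$ in $G$. If $\tilde\iota(\Gamma)$ were discrete, $\gamma_n$ would be central in $\Gamma$ for large $n$, which is impossible in a free product.

Next, a nonzero real subspace of $\mathfrak{sl}_2(\F_j)$ that is invariant under $\iota_j(\Gamma)$ is also invariant under the logarithms of its unipotent generators. So it contains a nonzero upper triangular nilpotent matrix and a nonzero lower triangular one. By Lie's theorem it cannot be a solvable subalgebra. Applying this to the projections of the radical of $\mathfrak h$, we see that $\mathfrak h$ is semisimple. We fix $j$ such that the projection of $\mathfrak h$ to $\mathfrak{sl}_2(\F_j)$ is nonzero. This projection contains a nonzero nilpotent matrix.

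For an integer $n\geq1$, let $z^0$ have $j$th coordinate $-4n$ and all others zero. Let $\mathcal E\subset\mathcal T$ be the following space of functions of the $j$th variable. If $\F_j=\R$, it consists of the polynomials in $w_j$ of degree at most $2n$. If $\F_j=\C$, it consists of the functions $\kappa_j^{-4n}P(\zeta_j,\bar\zeta_j)$, with $P$ of degree at most $2n$ in each argument. Then $\mathcal E$ is invariant under $|_{z^0}$, which we abbreviate to $|$. It is the representation $\mathrm{Sym}^{2n}$, respectively $\mathrm{Sym}^{2n}\otimes\overline{\mathrm{Sym}^{2n}}$, of $\SL_2(\F_j)$. Put $q=\dim\mathcal E$. In both cases, the fixed space of a nontrivial unipotent matrix has dimension at most $\sqrt q$. In particular, the space $\mathcal E_0$ of vectors fixed by the identity component $H^\circ$ has dimension at most $\sqrt q$.

For $v\in\mathcal E$, the function $c(\gamma)=v|D(\gamma)$ satisfies the cocycle identity $c(\gamma_1\gamma_2)=c(\gamma_1)|\gamma_2+c(\gamma_2)$.

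\begin{lemma}\label{lem:drift}
If $v\in\mathcal E\cap\mathcal T_{z^0}$, then $c$ is bounded on $\tilde\iota^{-1}(K_1)$ for every compact set $K_1\subset H$.
\end{lemma}

\begin{proof}
Suppose that $c$ is unbounded on $\tilde\iota^{-1}(K_1)$. Fix a norm on $\mathcal E$ and a compact neighborhood $K$ of $1$ in $H$ such that $\|e|g-e\|\le\|e\|/4$ for all $e\in\mathcal E$, $g\in K$. By density and compactness, there is a finite set $\Sigma\subset\Gamma$ such that, for each $g\in K_1K$, some $s\in\Sigma$ satisfies $sg\in K$. Choose $\gamma_0\in\tilde\iota^{-1}(K_1)$ with
\[
\|c(\gamma_0)\|>4\max\{\|c(s)|g\|:\ s\in\Sigma,\ g\in K_1K\}.
\]
Define $W_0=1$ and $W_i=s_i\gamma_0W_{i-1}$, where $s_i\in\Sigma$ is chosen so that $\tilde\iota(W_i)\in K$. The increment
\[
c(W_i)-c(W_{i-1})=c(s_i)|\gamma_0W_{i-1}+c(\gamma_0)|W_{i-1}
\]
is within $\|c(\gamma_0)\|/2$ of $c(\gamma_0)$. Hence $\|c(W_N)\|\ge N\|c(\gamma_0)\|/2$.

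On the other hand,
\[
D(W_N)=\sum_{i=1}^ND(s_i\gamma_0)W_{i-1},\qquad W_N-1=\sum_{i=1}^N(s_i\gamma_0-1)W_{i-1}.
\]
Apply \eqref{eq:fox} to the finitely many elements $s\gamma_0$, $s\in\Sigma$. We obtain
\[
\tfrac1N\tilde\iota(D(W_N))=\sum_a(t_a-1)*\alpha_{a,N}=\tfrac1N\big(\tilde\iota(W_N)-1\big)+\sum_b(u_b-1)*\beta_{b,N},
\]
where the measures $\alpha_{a,N},\beta_{b,N}$ have bounded total variation and are supported in a fixed compact set. Along a subsequence they converge weakly, and the left side converges to a cycle $\eta$. Then $v|\eta=\lim c(W_N)/N\ne0$, a contradiction.
\end{proof}

Let $v\in\mathcal E\cap\mathcal T_{z^0}$. Consider the closure of the subgroup $\{(c(\gamma),\tilde\iota(\gamma)):\gamma\in\Gamma\}$ in the semidirect product of $\mathcal E$ and $H$. By Lemma \ref{lem:drift}, its projection to $H$ is proper. So the projection is onto, and its kernel, being a compact subgroup of $\mathcal E$, is trivial. Thus $c$ extends to a continuous cocycle on $H$.

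By Whitehead's lemma there is $e\in\mathcal E$ such that the cocycle $\tilde c(g)=c(g)-(e|g-e)$ vanishes on the semisimple group $H^\circ$. Since $H^\circ$ is normal in $H$, the cocycle identity shows that $\tilde c$ takes values in $\mathcal E_0$. Fix $\ell\in L$ and $m\in M$ with $\ell_jm_j\ne0$. Evaluating $\tilde c$ at $t_\ell$ and $u_m$ gives
\[
(v-e)|(t_\ell-1)\in\mathcal E_0,\qquad e|(u_m-1)\in\mathcal E_0.
\]
So each of $v-e$ and $e$ lies in a fixed subspace of dimension at most $2\sqrt q$. Therefore $\mathcal T_{z^0}$ has codimension at least $q-4\sqrt q$. Letting $n\to\infty$ and using Lemma \ref{lem:deform}, we obtain part (i). \qed

\subsection{Proof of part (ii) in Theorem A}
We may assume that $j=1$. Through $\bar\iota_1$, the group $\Gamma$ acts on $\R^3\cup\{\infty\}$ by M\"obius transformations preserving the unit ball $\B$, our model of hyperbolic space. Let $\dist$ be the hyperbolic distance and $\|\gamma\|$ the operator norm of $\iota_1(\gamma)$, so that $\|\gamma\|^2=e^{\dist(0,\gamma0)}$. For $W\subset\Gamma$, let $\Ll(W)\subset S^2$ be the set of accumulation points of $\{\gamma0:\gamma\in W\}$. Let $W_L$ and $W_M$ be the sets of elements whose leftmost syllable lies in $L$ and in $M$, respectively.

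\begin{lemma}\label{lem:limit}
We have $\Ll(\Gamma)\ne S^2$, and $\Ll(W_L)\cap\Ll(W_M)$ is countable.
\end{lemma}

\begin{proof}
A geometrically finite group with limit set $S^2$ has finite covolume. If it is torsion-free, its Euler characteristic is then zero. But $L*M$ has Euler characteristic $-1$.

For the second claim we use a theorem of Floyd \cite{Floyd}. Give each edge of the Cayley graph at distance $n$ from $1$ the length $(1+n)^{-2}$. The completion is compact. Floyd proved that, for a geometrically finite Kleinian group, the map $\gamma\mapsto\gamma0$ extends continuously to the completion, and that only parabolic fixed points have more than one preimage. For the generators $t_a,u_b$, every path from $W_L$ to $W_M$ passes through $1$, so these two sets have disjoint closures in the completion. Hence $\Ll(W_L)\cap\Ll(W_M)$ consists of parabolic fixed points.
\end{proof}

\subsubsection{Passing to the sphere}
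Let $f\in I(L)$ with $\hat f\in I(M)$. Then
\begin{equation}\label{eq:cycle}
f=\sum_a(\pi(t_a)-1)f_a=\sum_b(\pi(u_b)-1)\tilde f_b
\end{equation}
with Schwartz functions $f_a,\tilde f_b$. We may assume that all these functions have the same parity in $x_1$.

In the even case, put $\Kk=L^2(\R^{d-2})$, $\rho=\pi'$, and
\[
\mathcal Bf(\zeta)=(1+|\zeta|^2)^{1/2}\int_\C f(x_1,\cdot)\overline{g_\zeta(x_1)}\,dx_1\in\Kk .
\]
The map $\mathcal B$ is injective on even functions, as the substitution $x_1\mapsto x_1^2$ turns it into a Fourier transform. By \eqref{eq:gauss-complex}, taking the Fourier transform in $x_1$ replaces $\zeta$ by $-1/\zeta$. Hence $\mathcal Bf$ is smooth on all of $S^2$. Again by \eqref{eq:gauss-complex}, $\mathcal B$ intertwines $\pi$ with the action
\begin{equation}\label{eq:kelvin}
(\gamma v)(p)=|(\gamma^{-1})'(p)|^{1/2}\rho(\gamma)v(\gamma^{-1}p).
\end{equation}

In the odd case we first apply the injective map $f\mapsto(\frac1{\pi i}\partial_{x_1}f,\,x_1f)$, where $\partial_{x_1}$ is the Wirtinger derivative. It produces even $\C^2$-valued functions. A computation on generators shows that it intertwines $\pi$ with $\pi\otimes\iota_1$. So we are back in the even case, with $\Kk=L^2(\R^{d-2})\otimes\C^2$ and $\rho=\pi'\otimes\iota_1$.

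In both cases $\|\rho(\gamma)\|\le\|\gamma\|$, and \eqref{eq:cycle} becomes an identity
\[
v=\sum_a(t_a-1)v_a=\sum_b(u_b-1)\tilde v_b
\]
in $C^\infty(S^2,\Kk)$. We must show that $v=0$.

\subsubsection{Harmonic continuation}
Let $\mathcal H$ be the space of smooth functions $\R^3\to\Kk$ that are harmonic outside $\overline\B$ and tend to zero at infinity. Formula \eqref{eq:kelvin} is a Kelvin transform, so it defines an action on $\mathcal H$, and
\begin{equation}\label{eq:laplace}
\Delta(\gamma h)=|(\gamma^{-1})'|^{5/2}\rho(\gamma)(\Delta h)\circ\gamma^{-1}.
\end{equation}
Extend $v_a$ and $\tilde v_b$ to elements of $\mathcal H$ by solving the exterior Dirichlet problem and then extending smoothly into $\B$. Put
\[
h_L=\sum_a(t_a-1)v_a,\qquad h_M=\sum_b(u_b-1)\tilde v_b,\qquad E=h_L-h_M.
\]
Outside $\B$, both $h_L$ and $h_M$ equal the harmonic extension of $v$. Thus $E$ is smooth and supported in $\overline\B$.

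\begin{lemma}\label{lem:series}
For $W\subset\Gamma$, the series $\sum_{\gamma\in W}\gamma E$ converges with all its derivatives, locally uniformly on $\R^3\setminus\Ll(W)$. Its sum is $O((1-|p|)^{-1})$ in $\B$. For each $h\in\mathcal H$, the series $\sum_{\gamma\in\Gamma}\Delta(\gamma h)$ converges absolutely in $\B$.
\end{lemma}

\begin{proof}
The function $E$ vanishes to infinite order on $S^2$, and $1-|\gamma^{-1}p|\asymp e^{-\dist(p,\gamma0)}$. Hence, for every $N$, a given derivative of $\gamma E$ at $p\in\B$ is
\[
O_N\big(\|\gamma\|^\beta e^{-N\dist(p,\gamma0)}\big).
\]
Here $\beta$ depends only on the order of the derivative, and $\beta=2$ for order zero. By \eqref{eq:laplace}, a bound of the same form holds for $\Delta(\gamma h)$. Since $\Gamma$ is discrete, the number of $\gamma$ with $\dist(p,\gamma0)\le R$ is $O(e^{2R})$, uniformly in $p$. Together with $\|\gamma\|^2\le e^{\dist(0,p)}e^{\dist(p,\gamma0)}$, this proves the last two claims.

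If a compact set is disjoint from $\Ll(W)$, then $|p-\gamma0|$ is bounded below for $p$ in this set and all but finitely many $\gamma\in W$. The formula for the distance in the ball then gives $e^{-\dist(p,\gamma0)}\lesssim1-|\gamma0|\asymp\|\gamma\|^{-2}$, which proves the first claim.
\end{proof}

The set $W_M$ is invariant under right multiplication by $L$, and $W_M\cup\{1\}$ is invariant under right multiplication by $M$. By telescoping,
\[
\sum_{\gamma\in W_M}\Delta(\gamma h_L)=0,\qquad\sum_{\gamma\in W_M}\Delta(\gamma h_M)=-\Delta h_M.
\]
It follows that $h_M-\sum_{\gamma\in W_M}\gamma E$ is harmonic on $\R^3\setminus\Ll(W_M)$. In the same way, $h_L+\sum_{\gamma\in W_L}\gamma E$ is harmonic on $\R^3\setminus\Ll(W_L)$. These two functions agree outside $\overline\B$. By Lemma \ref{lem:limit}, the intersection $\R^3\setminus\Ll(\Gamma)$ of their domains is connected, so they agree on it. Together they define a harmonic function on the complement of the countable compact set $\Ll(W_L)\cap\Ll(W_M)$.

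Let $h$ be the inner product of this function with a fixed vector of $\Kk$. It is bounded outside $\overline\B$ and is $O((1-|p|)^{-1})$ in $\B$. If the set of its non-removable singularities is nonempty, then this set, being countable and compact, has an isolated point $p_0$. For harmonic functions, $|h(p)|^{1/2}$ is at most a constant times the mean of $|h|^{1/2}$ over any ball centered at $p$ \cite[\S9, Lemma 2]{FS}. Taking the radius $|p-p_0|/2$, we get $h(p)=O(|p-p_0|^{-1})$. So $h-\lambda|p-p_0|^{-1}$ is harmonic near $p_0$ for some constant $\lambda$. Boundedness outside $\overline\B$ forces $\lambda=0$, a contradiction.

Thus $h$ is harmonic on $\R^3$ and tends to zero at infinity, so $h=0$. Hence $v=0$ and $f=0$. \qed

\subsection{Proof of part (iii) in Theorem A}
Let $\F_1=\R$, $L=\Z\ell$, $M=\Z m$ and $|\ell_1m_1|\ge1$; we allow equality for later use. After changing the signs of $\ell,m$ and rescaling $x_1$, we may assume that $\ell_1=m_1=\nu\ge1$. Put $t=t_\ell$, $u=u_m$. It is classical that $\Gamma$ acts faithfully and discretely on $\H$ through $\iota_1$. We write $\|\gamma\|=\|\iota_1(\gamma)\|$ and, for $\tau\in\H$,
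\[
y=\imag\tau,\qquad[\tau]=e^{\dist(\tau,i)}\asymp(1+|\tau|^2)/y,
\]
so that $\|\gamma\|^2=[\gamma i]$. Below, $\beta$ denotes an exponent that may grow from line to line but does not depend on $N$. For an integer $s\ge0$, let $\Kk_s$ be the Hilbert space of functions on $\R^{d-1}$ with squared norm $\sum_{|\alpha|+|\alpha'|\le s}\|x^\alpha\partial^{\alpha'}v\|_2^2$.

\begin{proposition}\label{prop:theta}
Suppose that $\|\pi'(\gamma)\|_{\Kk_s\to\Kk_s}\lesssim\|\gamma\|^\beta$ for $\gamma\in\Gamma$. Let $f\in V(L,M)$ have parity $\epsilon$ in $x_1$, and put $k=\frac12+\epsilon$. There is a holomorphic function $\Theta:\H\to\Kk_s$ with the following properties.
\begin{enumerate}[(a)]
\item $\Theta(\gamma\tau)=\gamma'(\tau)^{k/2-1}\pi'(\gamma)\Theta(\tau)$ for all $\gamma\in\Gamma$.
\item $\|\Theta(\tau)\|\lesssim[\tau]^\beta$ on $\H$. Within any bounded hyperbolic distance of the set $\{(2\nu-1)^{-1}\le|\tau|\le2\nu-1\}$, we have $\|\Theta(\tau)\|\lesssim_N[\tau]^{-N}$ for all $N$.
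\item If $\Theta=0$, then $f=0$.
\end{enumerate}
\end{proposition}

Part (iii) follows at once. Indeed, take $s=0$, so that $\pi'$ is unitary. If $\nu>1$, then by (b) the function $\Theta$ has boundary values zero on a real interval around $1$. So $\Theta=0$, and the even and odd parts of every $f\in V(L,M)$ vanish.

\begin{proof}[Proof of Proposition \ref{prop:theta}]
\emph{Step 1: an integral representation.} Expand $f=\sum_nh_n(x_1)f_n(x')$ as in \eqref{eq:laguerre}. The $f_n$ decrease rapidly in every Schwartz seminorm. Extend $\sum_nf_nw^{-n-1}$ smoothly from $|w|\ge1$ to $\C$, and let $\Phi_0$ be $1/\pi$ times the $\bar\partial$-derivative of the extension. Then $\Phi_0$ is smooth and supported in the closed unit disc, and Stokes' formula gives $\int\Phi_0w^n\,dA=f_n$, where $dA$ is Euclidean area. Using \eqref{eq:laguerre} and passing to $\H$, we obtain
\begin{equation}\label{eq:rep}
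f(x_1,x')=\int_\H g_\tau(x_1)\Phi(\tau,x')\,dA(\tau),
\end{equation}
where $\Phi$ is a Schwartz function on $\C\times\R^{d-1}$ that vanishes for $y\le0$.

We let $\Gamma$ act on $\Phi$, and on the functions $E$ constructed below, by
\[
(\gamma\Phi)(\gamma\tau)=\gamma'(\tau)^{k/2}|\gamma'(\tau)|^{-2}\pi'(\gamma)\Phi(\tau),\qquad(\gamma E)(\gamma\tau)=\gamma'(\tau)^{k/2-1}\pi'(\gamma)E(\tau).
\]
The operator $\bar\partial$ intertwines the second action with the first. The same formulas define an action of $S$, if we take for $\pi'(S)$ the Fourier transform in $x'$. By \eqref{eq:gauss-real}, a constant multiple of $\hat f$ is given by \eqref{eq:rep} with $S\Phi$ in place of $\Phi$. The function $S\Phi$ is again Schwartz.

\emph{Step 2: using the zeros.} Write $Q_\ell=\nu x_1^2+Q'(x')$ and $\tau=\varrho+iy$. Put
\[
\widehat\Phi(\omega,y)=\int_\R\Phi(\varrho+iy)e^{-\pi i\omega\varrho}\,d\varrho,\qquad\omega_n=\frac{Q'(x')-n}{\nu}\quad(n\in\Z),
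\]
suppressing the dependence on $x'$. Poisson summation gives $\sum_nt^n\Phi=\frac1{2\nu}\sum_n\widehat\Phi(\omega_n,y)e^{\pi i\omega_n\varrho}$. Define
\begin{equation}\label{eq:seed}
E_t=\frac1{i\nu}\sum_{n\in\Z}e_n(y)e^{\pi i\omega_n\varrho},\qquad e_n(y)=\int_0^y\widehat\Phi(\omega_n,y')e^{\pi\omega_n(y'-y)}\,dy'.
\end{equation}
If $\omega_n<0$, then $(\sqrt{-\omega_n},x')\in Z(L)$. The vanishing of \eqref{eq:rep} at this point says that
\begin{equation}\label{eq:seed2}
e_n(y)=-\int_y^\infty\widehat\Phi(\omega_n,y')e^{\pi\omega_n(y'-y)}\,dy'.
\end{equation}
This identity holds on an open set of $x'$, so it may be differentiated in $x'$.

We estimate $e_n$ by \eqref{eq:seed} when $\omega_ny\ge-1$, and by \eqref{eq:seed2} otherwise. In both cases the exponential factor is at most $e^\pi$. Derivatives in $x'$ only introduce polynomial factors in $x',y,y'$, and $\widehat\Phi$ is Schwartz and vanishes to infinite order at $y'=0$. For $y\le1$, the range of integration in the first case, and the inequality $|\omega_n|^{-1}<y$ in the second, supply a factor $y^N$. Summing over $n$, we find for $|\varrho|\le\nu$ that
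\begin{equation}\label{eq:seedbound}
\|E_t(\tau)\|_{\Kk_s}\lesssim_Ny^N\quad(y\le1),\qquad\|E_t(\tau)\|_{\Kk_s}\lesssim y^\beta\quad(y\ge1).
\end{equation}
By construction, $tE_t=E_t$ and $\bar\partial E_t=\sum_nt^n\Phi$. Applying this to $\hat f$, $S\Phi$ and $m$, we obtain a function $E_u$ with $uE_u=E_u$ and $\bar\partial E_u=\sum_nu^n\Phi$, such that $SE_u$ satisfies \eqref{eq:seedbound}.

\emph{Step 3: Poincar\'e series.} We call the cosets $\vv=\gamma\langle t\rangle$ and $\vv=\gamma\langle u\rangle$ \emph{vertices}, and put $E_\vv=\gamma E_t$ and $E_\vv=-\gamma E_u$, respectively. Let $(a,c)^{\mathsf T}$ be the first, respectively the second, column of $\iota_1(\gamma)$. It depends only on $\vv$. Put
\[
y_\vv(\tau)=y/|c\tau-a|^2 .
\]
This is the imaginary part of $\tau_0=\gamma^{-1}\tau$, respectively of $\tau_0=S\gamma^{-1}\tau$.

Let $Y_t$ be the set of vertices that contain a reduced word beginning with $t^{\pm1}$, and define $Y_u$ likewise. These sets partition the vertices. Moreover, $Y_t$ consists of $\langle t\rangle$ and the sets $t^nY_u$ with $n\ne0$, and symmetrically for $Y_u$. Induction on the word length gives
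\begin{equation}\label{eq:pingpong}
|a|\ge(2\nu-1)|c|+1\ \text{ on }Y_t,\qquad|c|\ge(2\nu-1)|a|+1\ \text{ on }Y_u .
\end{equation}
In particular $y_\vv(i)\le1$, and so $y_\vv(\tau)\le[\tau]$.

Given $\tau$, choose $\gamma\in\vv$ with $|\real\tau_0|\le\nu$. Then $e^{\dist(\tau,\gamma i)}=[\tau_0]\asymp y_\vv+1/y_\vv$ and $\|\gamma\|^2\le[\tau][\tau_0]$. By \eqref{eq:seedbound} and the hypothesis on $\pi'$,
\[
\|E_\vv(\tau)\|\lesssim_N[\tau]^\beta\min(1,y_\vv(\tau))^N .
\]
By discreteness, the number of vertices with $y_\vv(\tau)\ge1/R$ is $O(R+[\tau])$. Hence, for every set $Y$ of vertices,
\begin{equation}\label{eq:poincare}
\sum_{\vv\in Y}\|E_\vv(\tau)\|\lesssim_N[\tau]^\beta\sup_{\vv\in Y}\min(1,y_\vv(\tau))^N .
\end{equation}
Define
\[
F_t=\sum_{\vv\in Y_t}E_\vv,\qquad F_u=\sum_{\vv\in Y_u}E_\vv,\qquad\Theta=F_t+F_u .
\]
The series $\sum_\gamma\gamma\Phi$ converges absolutely and locally uniformly, by the same counting. In $\bar\partial F_t$, each term $\gamma\Phi$ with $\gamma$ beginning with $t^{\pm1}$ occurs twice, with opposite signs. Only the term $\gamma=1$ remains. So $\bar\partial F_t=\Phi$, and similarly $\bar\partial F_u=-\Phi$, in the sense of distributions. Thus $\Theta$ is holomorphic. It satisfies (a) because $\Gamma$ permutes the terms $E_\vv$.

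By \eqref{eq:pingpong}, we have $y_\vv\le y$ if $\vv\in Y_t$ and $|\tau|\le2\nu-1$. Likewise $y_\vv\le y/|\tau|^2$ if $\vv\in Y_u$ and $|\tau|\ge(2\nu-1)^{-1}$. In both cases $y_\vv\lesssim[\tau]^{-1}$, and this persists within bounded hyperbolic distance. So \eqref{eq:poincare} shows that $F_t$ is $O([\tau]^{-N})$ near the first region and that $F_u$ is $O([\tau]^{-N})$ near the second. This proves (b).

Finally, suppose that $\Theta=0$. The two regions cover $\H$, so $F_t=-F_u$ is $O([\tau]^{-N})$ everywhere. The function $g_\tau$ is holomorphic in $\tau$, and $\|g_\tau\|_2\lesssim[\tau]^\beta$. Substituting $\Phi=\bar\partial F_t$ in \eqref{eq:rep} and integrating by parts against cutoffs that exhaust $\H$, we obtain $f=0$.
\end{proof}

\section{Fourier uniqueness with ellipsoids}\label{sec:ellipsoids}

Here we prove Theorem \ref{thm:ellipsoids}. We first bring a pair of quadratic forms into the shape required by Theorem A.

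\begin{lemma}\label{lem:normal}
Let $A,B$ be invertible real symmetric matrices such that $AB$ is diagonalizable over $\C$. In suitable linear coordinates $\R^d\cong\A$, and in the dual coordinates on the Fourier side, the two quadratic forms are $Q_\ell$ and $Q_m$. The numbers $\ell_jm_j$ and their conjugates are the eigenvalues of $AB$, and $\F_j=\R$ exactly when $\ell_jm_j$ is real. If $A$ is positive definite, we may take $\A=\R^d$ and $\ell=\one$.
\end{lemma}

\begin{proof}
The operator $BA$ is self-adjoint for the bilinear form $A$, so its complex eigenspaces are orthogonal and nondegenerate. Choose a real orthogonal basis in each eigenspace with real eigenvalue. Choose a complex orthonormal basis in one of each pair of conjugate eigenspaces, and take the real parts of the lines it spans. After rescaling, the form $A$ becomes $Q_\ell$ with $\ell_j=\pm1$, and $BA$ acts on $\F_j$ as multiplication by an eigenvalue $\mu_j$. Then the form $B$ is $Q_m$ with $m_j=\mu_j/\ell_j$.
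\end{proof}

For the rest of this section, $\A=\R^d$, $L=\Z\one$ and $M=\Z(\mu_1,\dots,\mu_d)$. The critical case is $\mu_1=1$, in which $\bar\iota_1(\Gamma)$ is the congruence group $\Gamma(2)$. In this case we put
\[
\lambda_j=\tfrac2\pi\arcsin\sqrt{\mu_j}\in(0,1].
\]

For $0<\mu\le1$, consider the hyperbolic triangle
\[
\Delta_\mu=\{\tau\in\H:\ 0<\real\tau<1,\ |2\mu\tau-1|>1\}.
\]
It has ideal vertices at $0$ and $\infty$, and its third angle is $\arccos(2\mu-1)=\pi-2\arcsin\sqrt\mu$. The maps $\tau\mapsto\tau+2$ and $\tau\mapsto\tau/(1-2\mu\tau)$ are products of two reflections in its sides. Let $\phi_j:\Delta_1\to\Delta_{\mu_j}$ be the conformal map that fixes $0$ and $\infty$ and takes $1$ to the third vertex. The reflections of the ideal triangle $\Delta_1$ tile $\H$. So, by the reflection principle, $\phi_j$ extends to a holomorphic map $\H\to\H$ with
\begin{equation}\label{eq:embedding}
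\phi_j'\ne0,\qquad\phi_j\circ\iota_1(\gamma)=\iota_j(\gamma)\circ\phi_j\quad(\gamma\in\Gamma).
\end{equation}
If $\mu_j=1$, then $\phi_j$ is the identity.

We need the behavior of $\phi_j$ at the three cusps. Reflection at $\infty$ and at $0$ shows that
\begin{equation}\label{eq:cusps}
\phi_j(\tau)-\tau\qquad\text{and}\qquad-1/\phi_j(-1/\tau)-\mu_j\tau
\end{equation}
are $2$-periodic and holomorphic at $i\infty$. Near the vertex $1$, the coordinate $\varsigma=1/(1-\tau)$ maps $\Delta_1$ to a vertical strip of width one. Suppose that $\mu_j<1$, and let $v_j$ be the finite vertex of $\Delta_{\mu_j}$. Its angle is $\pi(1-\lambda_j)$, so reflection gives
\[
\frac{\phi_j-v_j}{\phi_j-\bar v_j}=e^{\pi i(1-\lambda_j)\varsigma}\chi_j(e^{\pi i\varsigma}),
\]
with $\chi_j$ holomorphic and nonzero at $0$. Let $\theta(\tau)=\sum_{n\in\Z}e^{\pi in^2\tau}$, which has no zeros in $\H$, and put $Y=\imag\varsigma$. As $\tau\to1$ in $\overline{\Delta_1}$, we therefore have
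\begin{equation}\label{eq:third}
|\phi_j'(\tau)|=Y^{O(1)}e^{-\pi(1-\lambda_j)Y},\qquad|\theta(\tau)|=Y^{O(1)}e^{-\pi Y/4},
\end{equation}
where $Y^{O(1)}$ denotes a quantity between two fixed powers of $Y$. The first estimate is trivial if $\mu_j=1$, and the second is classical. The same estimates hold at $-1$, by the symmetry $\tau\mapsto-\bar\tau$.

\begin{proposition}\label{prop:critical-unique}
If $\mu_1=1$ and $\sum_j\lambda_j\ge4$, then $V(L,M)=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:embedding} and the Schwarz--Pick lemma, $\|\iota_j(\gamma)\|\lesssim\|\iota_1(\gamma)\|$. Conjugation by $\pi_j(\gamma)$ acts linearly on the operators $x_j$ and $\partial_{x_j}$, with coefficients that are $O(\|\iota_j(\gamma)\|)$. So the hypothesis of Proposition \ref{prop:theta} holds for every $s$.

Let $f\in V(L,M)$ have parity $\epsilon_1$ in $x_1$, and let $\Theta$ be the function given by that proposition for a large $s$. Fix $\epsilon_2,\dots,\epsilon_d\in\{0,1\}$, and put $k_j=\frac12+\epsilon_j$ and $\varkappa=k_1+\dots+k_d$. For $z=(z_2,\dots,z_d)\in\H^{d-1}$, let $g_z=\prod_{j\ge2}x_j^{\epsilon_j}e^{\pi iz_jx_j^2}$. If $s$ is large enough, the $L^2$ inner product satisfies
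\begin{equation}\label{eq:pairing}
|(v,g_z)|\lesssim\|v\|_{\Kk_s}\prod_{j\ge2}|z_j+i|^{-k_j}.
\end{equation}
To see this, apply Plancherel's theorem and \eqref{eq:gauss-real} in the variables for which $|z_j|>1$, and then estimate by a weighted $L^1$ norm. Define
\[
\Psi(\tau)=|\theta(\tau)|^{2\varkappa-4}\sup_{z\in\H^{d-1}}|(\Theta(\tau),g_z)|\prod_{j\ge2}\frac{|\phi_j(\tau)-\bar z_j|^{k_j}}{|\phi_j'(\tau)|^{k_j/2}}.
\]
By \eqref{eq:pairing}, $\Psi$ is the norm of a holomorphic function with values in the Banach space of bounded functions of $z$. Hence $\log\Psi$ is subharmonic.

We claim that $\Psi$ is $\Gamma$-invariant. Write $\gamma_j=\iota_j(\gamma)$, and replace $\tau$ by $\gamma_1\tau$ and each $z_j$ by $\gamma_jz_j$. By Proposition \ref{prop:theta}(a), \eqref{eq:gauss-real} and unitarity, $|(\Theta,g_z)|$ is multiplied by
\[
|\gamma_1'(\tau)|^{k_1/2-1}\prod_{j\ge2}|\gamma_j'(z_j)|^{-k_j/2}.
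\]
By \eqref{eq:embedding}, the $j$th fraction is multiplied by $|\gamma_j'(z_j)\gamma_1'(\tau)|^{k_j/2}$. Finally, $|\theta|^{2\varkappa-4}$ is multiplied by $|\gamma_1'(\tau)|^{1-\varkappa/2}$. The product of these factors is $1$.

Thus $\log\Psi$ descends to $\H/\Gamma(2)$, a sphere with three punctures. At the cusps $0$ and $\infty$, Proposition \ref{prop:theta}(b), \eqref{eq:cusps} and \eqref{eq:pairing} show that $\Psi$ grows at most like a power of the height in the cusp. The two ends of $\Delta_1\cup(-\Delta_1^*)$ at $\pm1$, where $*$ denotes complex conjugation, make up the third cusp. They lie within bounded distance of the geodesic $|\tau|=1$. There, Proposition \ref{prop:theta}(b) and \eqref{eq:third} give
\[
\Psi(\tau)\lesssim_NY^{-N}\exp\Big(\pi Y\Big(1-\frac12\sum_{j=1}^dk_j\lambda_j\Big)\Big)\le Y^{-N},
\]
because $k_j\ge\frac12$ and $\sum_j\lambda_j\ge4$.

So at each puncture, $\log\Psi\le o(\log(1/|q|))$ in a local coordinate $q$. Hence $\log\Psi$ extends subharmonically to the sphere and is constant. Since $\Psi\to0$ at the third cusp, $\Psi=0$. The functions $g_z$ of all parities span a dense subspace of $L^2(\R^{d-1})$, so $\Theta=0$ and $f=0$.
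\end{proof}

The example in the opposite case is a contour integral of the kind introduced in \cite{RV}, taken along the curve $(\phi_1,\dots,\phi_d)$.

\begin{proposition}\label{prop:critical-example}
If $\mu_1=1$ and $\sum_j\lambda_j<4$, then
\[
f(x)=\int_{-1}^1\theta(\tau)^{4-d}\prod_{j=1}^d\phi_j'(\tau)^{1/4}e^{\pi i\phi_j(\tau)x_j^2}\,d\tau
\]
belongs to $V(L,M)$ and satisfies $f(0)=2$. The integral is along the upper unit semicircle, and the roots are positive on the imaginary axis.
\end{proposition}

\begin{proof}
By \eqref{eq:third}, near $\pm1$ the function $\theta^{4-d}\prod_j(\phi_j')^{1/4}$ has size $Y^{O(1)}e^{-\pi Y(4-\sum_j\lambda_j)/4}$. The Schwartz seminorms of the Gaussians grow at most like powers of $Y$. So $f\in\Ss(\R^d)$.

If $|x|^2$ is an integer, the integrand is $2$-periodic, by \eqref{eq:cusps}. Deform the path into the vertical segments from $\pm1$ to $\pm1+iR$ and the horizontal segment joining their tops. The vertical contributions cancel. As $R\to\infty$, the integrand on the horizontal segment tends to $1$ if $x=0$, and to $0$ otherwise. Hence $f(0)=2$ and $f|_{Z(L)}=0$.

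Put $\psi_j(\tau)=-1/\phi_j(-1/\tau)$. We use \eqref{eq:gauss-real}, the identity $\theta(-1/\tau)=(\tau/i)^{1/2}\theta(\tau)$, and the substitution $\tau\mapsto-1/\tau$, to obtain
\[
\hat f(\xi)=\int_{-1}^1\theta(\tau)^{4-d}\prod_{j=1}^d\psi_j'(\tau)^{1/4}e^{\pi i\psi_j(\tau)\xi_j^2}\,d\tau .
\]
By \eqref{eq:cusps}, $\psi_j(\tau)-\mu_j\tau$ is $2$-periodic and holomorphic at $i\infty$. So the same deformation shows that $\hat f(\xi)=0$ whenever $\sum_j\mu_j\xi_j^2$ is a positive integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipsoids}]
By Lemma \ref{lem:normal}, the space in question is $V(L,M)$. If $\mu_1>1$, it is zero by part (iii) of Theorem A. If $\mu_1=1$, we apply Propositions \ref{prop:critical-unique} and \ref{prop:critical-example}.

If $\mu_1<1$, then $\iota_j(tu)$ has trace $2-4\mu_j\in(-2,2)$ for every $j$. So the powers of $\bar\iota(tu)$ stay in a compact set, although $tu$ has infinite order in $\Gamma$. Hence $\bar\iota$ cannot be injective with discrete image, and part (i) of Theorem A applies.
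\end{proof}

\section{Fourier uniqueness with hyperbolas}

To apply part (ii) of Theorem A, we need to pass from vanishing to divisibility. The second case of the next lemma is used in \S\ref{sec:lattices}.

\begin{lemma}\label{lem:division}
Let $f\in\Ss(\A)$ vanish on $Z(L)$. Then $f\in I(L)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $L=\Z\ell$, and $Q_\ell$ is nondegenerate and indefinite;
\item $\A=\C$, $L$ is a lattice, and all derivatives of $f$ of order at most two vanish at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the map $\mathbf Q=(Q_{\ell^a})_a$ is a submersion away from the origin. So Hadamard's lemma gives, near each $x_0\ne0$, a representation $f=\sum_a(e^{2\pi iQ_{\ell^a}}-1)f_a$ with smooth $f_a$. For $|x_0|\ge1$, the maps $y\mapsto\mathbf Q(x_0+y/|x_0|)-\mathbf Q(x_0)$ are submersions on a fixed small ball, with uniform bounds. Hence the derivatives of the $f_a$ are bounded by powers of $|x_0|$ times nearby derivatives of $f$. A partition of unity reduces the problem to a neighborhood of the origin.

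There, $e^{2\pi iQ}-1$ is $Q$ times a smooth nonvanishing function. The Taylor series of $f$ lies in the ideal generated by the $Q_{\ell^a}$. In case (a), this is because each homogeneous part vanishes on the real cone $Q_\ell=0$, and is therefore divisible by the indefinite form $Q_\ell$. In case (b), the ideal is generated by $x^2$ and $\bar x^2$, so it contains all monomials of degree three. By Borel's lemma, we may therefore assume that $f$ vanishes to infinite order at $0$. Now apply Hadamard's lemma on dyadic annuli, rescaled to unit size. This gives $f=\sum_aQ_{\ell^a}f_a$ near $0$, with smooth functions $f_a$ that vanish to infinite order there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:riley}]
Take $\A=\C$, $L=\Z$ and $M=\Z\mu$, so that $\bar\iota(\Gamma)=\Gamma_\mu$. The origin is a limit point of both $Z(L)$ and $Z(M)$, so $V(L,M)$ is the space in the theorem. If $\mu\in\mathcal R$ or $\mu$ is a cusp, then $\bar\iota$ is injective with geometrically finite image. Lemma \ref{lem:division}(a) and part (ii) of Theorem A give $V(L,M)=0$. If $\mu\notin\overline{\mathcal R}$, then by \cite{OM} the map $\bar\iota$ is not injective with discrete image, and part (i) applies.

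For the last assertion we use Lemma \ref{lem:normal}. Since $\mathcal R$ is symmetric under conjugation, $\ell_jm_j\in\mathcal R$ for some $j$. If this number is real, its modulus exceeds $1$, and part (iii) of Theorem A applies. Otherwise $\F_j=\C$, so both forms are indefinite, and $\bar\iota_j(\Gamma)$ is conjugate to $\Gamma_{\ell_jm_j}$. We conclude by Lemma \ref{lem:division}(a) and part (ii).
\end{proof}

\section{An application to square roots of lattices}\label{sec:lattices}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
For (i), take $\A=\R^d$, and let $L,M$ be the dual lattices of $\Lambda_1,\Lambda_2$. Then $Z(L)=\sqrt{\Lambda_1}\setminus\{0\}$ and $Z(M)=\sqrt{\Lambda_2}\setminus\{0\}$. Radchenko and Stoller proved, using results on lattices in Lie groups of higher rank, that for $d\ge2$ the subgroup of $\PSL_2(\R)^d$ generated by an upper and a lower unipotent lattice is never both discrete and their free product; see \cite[\S1.5]{RS}. By part (i) of Theorem A, $V(L,M)$ is infinite dimensional. Vanishing at the origin imposes only two more linear conditions.

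For (ii), take $\A=\C$ and $L=M=\alpha^{-1}\Z[i]$, so that $Z(L)=\{x\ne0:x^2\in\alpha\Z[i]\}$. If $\alpha>1$, the element $t_{1/\alpha}u_{1/\alpha}$ has trace $2-4\alpha^{-2}$ and is elliptic. Part (i) of Theorem A applies, and the conditions at the origin are finite in number.

Suppose that $\alpha\le1$, and use the upper half-space model of hyperbolic space. The vertical prism $\Pi$ over the square $|\real\zeta|,|\imag\zeta|\le1/\alpha$ is a fundamental polyhedron for $\bar\iota(L)$, and it contains the unit half-ball. Its image $S\Pi$ is a fundamental polyhedron for $\bar\iota(M)$, and it contains the exterior of that half-ball. By Klein's combination theorem \cite[Ch.~VII]{Maskit}, $\bar\iota$ is injective, and its image is discrete with the finite-sided fundamental polyhedron $\Pi\cap S\Pi$. So the image is geometrically finite. Lemma \ref{lem:division}(b) and part (ii) of Theorem A now show that $f=0$.
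\end{proof}

\end{document}
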